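\documentclass[11pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\tF}{\widetilde F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Effective junction conditions for asymmetric exclusion processes on networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study asymmetric exclusion processes, and more generally attractive misanthrope processes, on a network whose edges are long and whose vertices carry arbitrary local monotone dynamics. We prove the hydrodynamic limit in the Euler scaling, for all initial configurations that have a macroscopic profile. The density solves a scalar conservation law on each edge and an $L^1$-contractive junction condition at each vertex. This condition is given by the limit of the stationary currents in larger and larger truncated systems. There is no restriction on the degree of the vertices, and the fluxes need not be concave or unimodal.
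\end{abstract}

\section{Introduction}\label{sec:intro}
This article is concerned with the large scale behavior of driven particles on a graph made of $m$ half-lines attached to a finite junction. The basic example is the totally asymmetric simple exclusion process (TASEP) on two roads that merge into one. On the lattice $\Z$, Rezakhanlou \cite{Rez} proved that the rescaled density of particles converges to the entropy solution of a scalar conservation law; see also \cite{BGRS}. On a network one expects the same equation on each edge. The problem is to decide whether the density converges at all, and to find the condition that it satisfies at a vertex.

Answers are known when the vertex has degree one or two. Sepp\"al\"ainen \cite{Sep} treated the TASEP with a slow bond. Bahadoran \cite{Bah04} treated finite perturbations of a large class of systems on $\Z$. He proved that the limit is determined by the maximal current $\varphi$ allowed by the perturbation, provided that $\min(f,\varphi)$ is first nondecreasing and then nonincreasing, $f$ being the flux. In \cite{Bah12} he dealt with boundaries in contact with equilibrium reservoirs. For vertices of higher degree, exclusion processes have been much studied in physics, by simulations and mean field approximations \cite{BPB,EPK,NKP}. To our knowledge, no hydrodynamic limit has been proved there, even for the merging TASEP. With three branches or more there is no common height function, the invariant measures are unknown, and a single number no longer describes the junction.

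On the macroscopic side, many junction conditions have been proposed since \cite{HR,CGP}. Those which lead to an $L^1$ contraction are encoded by the \emph{germs} of Andreianov, Karlsen and Risebro \cite{AKR}; see \cite{AC} for fluxes of general shape and \cite{ACD,MFR} for networks. Junction conditions have been derived from vanishing viscosity \cite{ACD}, from a follow-the-leader model on a bifurcation \cite{CF}, and from conservation laws with periodic traffic lights \cite{CFM}.

We prove the hydrodynamic limit for any number of branches and any local monotone dynamics at the junction. The method comes from the work of Achdou, Oudet and Tchou \cite{AOT} on Hamilton-Jacobi equations with an oscillatory interface, which builds on \cite{AT,GIM}. There, the effective interface condition is the limit of ergodic constants in expanding truncated domains. The truncated problems yield a corrector in an unbounded domain, and its slopes at infinity are controlled well enough for it to replace the reduced test-functions of \cite{IM}. In the present work, the ergodic constants are the stationary currents of the particle system cut at distance $L$ from the junction. The correctors are invariant measures of the infinite system, and their slopes at infinity are densities.

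Two new difficulties appear. First, the densities at infinity of a corrector are random, and the truncated problems only control certain expectations. We show that these densities are determined by the initial state of the corrector. They are therefore independent of the process to which the corrector is compared, and this makes the control in expectation sufficient. Second, the comparison requires that there be no oscillations at intermediate scales. We exclude them by compensated compactness \cite{Tar}, a tool introduced for particle systems by Fritz and T\'oth, see \cite{FT}. Our version uses a quadratic interaction functional in the spirit of \cite{GP}. The use of coupling to obtain entropy inequalities is due to \cite{Rez}.

The rest of \S~\ref{sec:intro} describes the model and states the main result. The coupling is set up in \S~\ref{sec:coupling}, and the behavior inside the branches is the subject of \S~\ref{sec:bulk}. In \S~\ref{sec:flux} we study the truncated systems and construct the correctors, whose densities at infinity are identified in \S~\ref{sec:corr}. The comparison principle for the limit problem is in \S~\ref{sec:comp}. The main theorem is proved in \S~\ref{sec:proof}, where it is also extended to finite networks.

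\subsection{The geometry}
Fix positive integers $m$, $K$, $R$ and a finite set $\Lambda_0$, possibly empty. The \emph{star} consists of $\Lambda_0$ and of the sites $(\al,x)$, where $\al\in\{1,\dots,m\}$ is the branch and $x\ge1$ is an integer. The \emph{junction} is the finite set
\[
\Lambda=\Lambda_0\cup\{(\al,x):\ x\le R\}.
\]
A configuration $\eta$ assigns to each site a number of particles in $\{0,\dots,K\}$. All branches are oriented away from the junction, so an incoming road has a negative flux.

\subsection{The particle system}
A particle jumps from $(\al,x)$ to $(\al,y)$, when $\max(x,y)>R$, at rate
\begin{equation}\label{eq:rate}
p_\al(y-x)\,b_\al\big(\eta(\al,x),\eta(\al,y)\big).
\end{equation}
It jumps from $s\in\Lambda$ to $s'\in\Lambda$ at rate $b_{ss'}(\eta(s),\eta(s'))$. Particles may also be created and removed at $s\in\Lambda$, at rates $b_s^+(\eta(s))$ and $b_s^-(\eta(s))$.

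\subsubsection{Standing assumptions}
\begin{description}
\item[{[H0]}] The function $p_\al:\Z\to[0,\infty)$ is supported in $[-R,R]\setminus\{0\}$, and $\gamma_\al=\sum_z zp_\al(z)\neq0$. For each $z\ne0$, either $z$ or $-z$ is a sum of elements of the support of $p_\al$.
\item[{[H1]}] The function $b_\al:\{0,\dots,K\}^2\to[0,1]$ is nondecreasing in its first argument and nonincreasing in the second. Moreover $b_\al(n,n')>0$ if and only if $n\ge1$ and $n'\le K-1$.
\item[{[H2]}] There are weights $w_\al(n)>0$, $0\le n\le K$, such that for every $\lambda\in\R$ the product measure with marginal proportional to $w_\al(n)e^{\lambda n}$ is invariant for the process on $\Z$ with rates \eqref{eq:rate}.
\item[{[H3]}] The nonnegative functions $b_{ss'}$ have the same monotonicity as $b_\al$, and vanish if $n=0$ or $n'=K$. The functions $b_s^+\ge0$ are nonincreasing with $b_s^+(K)=0$. The functions $b_s^-\ge0$ are nondecreasing with $b_s^-(0)=0$.
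\end{description}
These assumptions are in force throughout. No irreducibility is required at the junction. For $K=1$ the model is the finite range asymmetric exclusion process, and [H2] holds automatically. For $K\ge2$, [H2] holds for the misanthrope processes of Cocozza-Thivent \cite{Coc}.

\subsubsection{The fluxes}
For $\rho\in[0,K]$, let $\theta_{\al,\rho}$ be the marginal in [H2] with mean $\rho$; it is a Dirac mass if $\rho\in\{0,K\}$. Let $\nu_{\al,\rho}$ be the corresponding product measure. The laws $\theta_{\al,\rho}$ increase stochastically with $\rho$. The flux in the branch $\al$ is
\[
f_\al(\rho)=\gamma_\al\sum_{n,n'}b_\al(n,n')\,\theta_{\al,\rho}(n)\,\theta_{\al,\rho}(n').
\]
It is real analytic on $[0,K]$ and vanishes exactly at $0$ and $K$. Hence
\begin{equation}\label{eq:nl}
f_\al \text{ is not affine on any nontrivial interval.}
\end{equation}
For $K=1$, $f_\al$ is a multiple of $\rho(1-\rho)$. In general it need not be unimodal. For instance, take $K=2$, $b(2,0)=1$, $b(1,0)=b(2,1)=1/2$ and $b(1,1)=\delta\le1/2$. Then [H2] holds with $w=(1,1,\delta)$, and the flux has two humps when $\delta$ is small.

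\subsection{The conservation law}
Set
\begin{equation}\label{eq:q}
q_\al(a,c)=\one_{a>c}\,\big(f_\al(a)-f_\al(c)\big),\qquad\text{so that}\qquad q_\al(a,c)-q_\al(c,a)=f_\al(a)-f_\al(c).
\end{equation}
The function $q_\al$ is Lipschitz continuous. A measurable function $u_\al:(0,\infty)^2\to[0,K]$ is an \emph{entropy solution} of $\partial_tu_\al+\partial_xf_\al(u_\al)=0$ if, for all $c\in[0,K]$, in the sense of distributions,
\begin{equation}\label{eq:entropy}
\partial_t(u_\al-c)^++\partial_xq_\al(u_\al,c)\le0,\qquad \partial_t(c-u_\al)^++\partial_xq_\al(c,u_\al)\le0 .
\end{equation}
We use two classical results on such solutions.
\begin{itemize}
\item (Kruzhkov \cite{Kru}.) Two entropy solutions satisfy $\partial_t(u_\al-v_\al)^++\partial_xq_\al(u_\al,v_\al)\le0$ in $(0,\infty)^2$.
\item (Vasseur \cite{Vas}.) If the flux is smooth and satisfies \eqref{eq:nl}, then an entropy solution has traces $u_\al(0+,x)$ and $u_\al(t,0+)$, which are attained as essential limits in $L^1_{\rm loc}$.
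\end{itemize}

\begin{definition}\label{def:sol}
Let $F:[0,K]^m\to\R^m$, and let $u^0:(0,\infty)\to[0,K]^m$ be measurable. An \emph{$F$-solution} with initial datum $u^0$ is a vector $u=(u_\al)$ of entropy solutions such that $u(0+,\cdot)=u^0$ and
\begin{equation}\label{eq:junction}
f_\al\big(u_\al(t,0+)\big)=F_\al\big(u(t,0+)\big),\qquad \al=1,\dots,m,\quad\text{for a.e. }t>0 .
\end{equation}
\end{definition}
Condition \eqref{eq:junction} says that the trace belongs to the germ
\[
\cG=\{\kappa\in[0,K]^m:\ F_\al(\kappa)=f_\al(\kappa_\al)\text{ for all }\al\}.
\]
We always choose the representative of $u$ that is weakly continuous in time. The Godunov flux is $g_\al(a,c)=\min_{[a,c]}f_\al$ if $a\le c$, and $g_\al(a,c)=\max_{[c,a]}f_\al$ if $a\ge c$.

\subsection{Main result}
For $k\in[0,K]^m$ and $L\ge2R$, cut each branch $\al$ after the site $L$ and attach to it a reservoir of density $k_\al$. Let $F^L_\al(k)$ be the stationary current in the branch $\al$ of this finite system; the precise definition is in \S~\ref{sec:trunc}.

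A sequence of possibly random configurations $\eta_0^N$ \emph{has profile} $u^0$ if, for all $\al$ and all $\chi\in C_c([0,\infty))$, the sums $N^{-1}\sum_x\chi(x/N)\eta^N_0(\al,x)$ converge in probability to $\int\chi u^0_\al\,dx$. We write $\tau_x$ for the shift by $x$.

\begin{theorem}\label{th:main}
\begin{enumerate}
\item As $L\to\infty$, $F^L$ converges uniformly to a Lipschitz continuous map $F$, and
\begin{equation}\label{eq:diss}
\sum_{\al:\,k_\al>k'_\al}\big(F_\al(k)-F_\al(k')\big)\le0\qquad\text{for all }k,k'\in[0,K]^m .
\end{equation}
\item For every $u^0$ there is a unique $F$-solution $u$. If $\eta^N$ is the process started from configurations with profile $u^0$, then for all $\al$, $T>0$ and $\chi\in C_c([0,\infty))$,
\begin{equation}\label{eq:hydro}
\sup_{t\le T}\Big|\frac1N\sum_{x\ge1}\chi\Big(\frac xN\Big)\eta^N_{Nt}(\al,x)-\int_0^\infty\chi(x)\,u_\al(t,x)\,dx\Big|\longrightarrow0
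\end{equation}
in probability. Moreover, for every local function $\psi$ and every $\phi\in C_c((0,\infty)^2)$,
\begin{equation}\label{eq:loceq}
\frac1N\int_0^\infty\sum_{x\ge1}\phi\Big(t,\frac xN\Big)\psi\big(\tau_x\eta^N_{Nt}(\al,\cdot)\big)\,dt\longrightarrow\iint\phi\;\nu_{\al,u_\al(t,x)}(\psi)\,dx\,dt
\end{equation}
in probability.
\item For every $k\in[0,K]^m$ there exists $\kappa\in\cG$ such that $f_\al(\kappa_\al)=g_\al(\kappa_\al,k_\al)$ for all $\al$. For any such $\kappa$, one has $F_\al(k)=f_\al(\kappa_\al)$. In particular, $F(k)$ is the vector of fluxes at the junction for the $F$-solution with constant initial datum $k$.
\end{enumerate}
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item The microscopic junction enters the limit only through $F$, which plays the part of the effective Hamiltonian of \cite{AOT}. In that paper the truncated constants converge because they are monotone in the size of the domain. We have no such monotonicity, and the convergence of $F^L$ is obtained together with the hydrodynamic limit.
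\item A closed formula for $F$ should not be expected. For the TASEP with one slow bond, merely deciding whether $F$ differs from its unperturbed value was the slow bond problem, solved in \cite{BSS}.
\item Let $K=1$. Then $g_\al(\cdot,k_\al)$ depends only on $\min(k_\al,1/2)$ if $\gamma_\al<0$, and only on $\max(k_\al,1/2)$ if $\gamma_\al>0$. By point 3 of the theorem, the currents through the junction are thus functions of the \emph{demands} of the incoming roads and of the \emph{supplies} of the outgoing ones. This structure is usually postulated in traffic models.
\item For $m=2$, the theorem needs no unimodality and allows different dynamics on the two sides. It does not contain \cite{Bah04}, where the bulk dynamics is more general than ours. For $m=1$, it covers every local monotone boundary mechanism.
\end{enumerate}

\section{Coupling the processes}\label{sec:coupling}
\subsection{The graphical construction}
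To each $\al$ and each $(x,y)\in\Z^2$ we attach a Poisson clock of rate $p_\al(y-x)$. Each ring carries an independent uniform mark in $[0,1]$, and a particle jumps from $x$ to $y$ if the mark is smaller than the current value of $b_\al$. The transitions in $\Lambda$ are generated in the same way by their own clocks. A process on the star uses these, together with the clocks $(\al,x,y)$ for which $\max(x,y)>R$. All the processes below are Feller, and local functions form a core for their generators \cite{Lig85}.

Let $\cQ$ be the set of rational numbers in $[0,K]$. For $c\in\cQ$, an \emph{equilibrium process} $\zeta^{\al,c}$ is a process on $\Z$ that uses all the clocks $(\al,x,y)$ and has initial law $\nu_{\al,c}$. A \emph{coupled family} consists of finitely many processes on the star and of one equilibrium process for each $(\al,c)$, all driven by the same clocks. The initial states are independent of the clocks. Their joint law is arbitrary, apart from the prescribed marginals $\nu_{\al,c}$.

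\subsection{Discrepancies}
Given two members $\eta,\xi$ of a coupled family, let $U=(\eta-\xi)^+$ and $V=(\xi-\eta)^+$. When we work in one branch, we drop the index $\al$.

\begin{lemma}\label{lem:disc}
When a jump clock used by both processes rings, there are three possibilities: $U$ and $V$ do not change; one unit of $U$ or of $V$ moves between the two sites concerned, and the other field does not change; or one unit of $U$ and one unit of $V$ are destroyed. Creations and removals of particles can only destroy units of $U$ or $V$.
\end{lemma}
\begin{proof}
Suppose that only $\eta$ jumps, from $x$ to $y$. By monotonicity of the rate, $\eta(x)>\xi(x)$ or $\eta(y)<\xi(y)$. If only the first inequality holds, a unit of $U$ moves from $x$ to $y$. If only the second holds, a unit of $V$ moves from $y$ to $x$. If both hold, one unit of each is destroyed. The case when only $\xi$ jumps is symmetric. If only $\eta$ gains a particle at $s$, then $\eta(s)<\xi(s)$, and if only $\eta$ loses one, then $\eta(s)>\xi(s)$.
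\end{proof}

The mean displacement of $U$ per unit time due to the clocks $(x,\cdot)$ is $J(\tau_x\eta,\tau_x\xi)$, where
\begin{equation}\label{eq:J}
J(\eta,\xi)=\sum_z zp(z)\,\one_{\{\eta(0)\ge\xi(0),\ \eta(z)\ge\xi(z)\}}\big(b(\eta(0),\eta(z))-b(\xi(0),\xi(z))\big).
\end{equation}
Note that $J(\eta,\xi)=0$ if $\eta\le\xi$, and that $J(\eta,\xi)=J(\eta,0)-J(\xi,0)$ if $\eta\ge\xi$. The mean of $J(\cdot,0)$ under $\nu_\rho$ is $f(\rho)$.

For $x\ge R$, let $C_x(t)$ be the net number of units of $U$ that have moved across the bond $(x,x+1)$, away from the junction, up to time $t$. Let $D_{x,x'}(t)$ be the number of units of $U$ destroyed in $(x,x']$ up to time $t$. Then
\begin{equation}\label{eq:balance0}
|C_x(t)-C_{x'}(t)-D_{x,x'}(t)|\le K(x'-x).
\end{equation}

The next lemma goes back to \cite{Lig76,Coc}. A short proof is given in Appendix~\ref{app}.
\begin{lemma}\label{lem:order}
If a probability measure is shift invariant and invariant for the coupled dynamics of two processes on $\Z$, then it is carried by $\{\eta\le\xi\}\cup\{\eta\ge\xi\}$.
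\end{lemma}

\subsection{Empirical measures}
Consider a sequence of coupled families indexed by $N$, with the same list of members. Let $\sigma_t$ be the list of the configurations at time $t$ of the members that live on the branch $\al$, the processes on the star being extended by $0$ to $x\le0$. It takes values in a compact metric space $X$. Define a random measure $\Pi^N=\Pi^N_\al$ on $[0,\infty)^2\times X$ by
\[
\langle\Pi^N,\phi\,\psi\rangle=\frac1N\int_0^\infty\sum_{x\ge1}\phi\Big(t,\frac xN\Big)\psi(\tau_x\sigma_{Nt})\,dt .
\]
We regard $U=(\eta(0)-\xi(0))^+$ and $J$ as functions on $X$.

\begin{lemma}\label{lem:balance}
Let $x_0\ge R$, and let $\phi\in C^2_c((0,\infty)\times[0,\infty))$ be independent of $x$ for small $x$. Then
\begin{equation}\label{eq:balance}
\langle\Pi^N,\partial_t\phi\,U+\partial_x\phi\,J\rangle+\frac1N\int\phi(t,0)\,d\,[C_{x_0}(Nt)]=\frac1N\sum_{(t,y)}\phi\Big(t,\frac yN\Big)+o(1),
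\end{equation}
where the sum runs over the units of $U$ destroyed at a time $Nt$ and a site $y>x_0$, and $o(1)$ tends to $0$ in $L^2$. In particular, for each compact set $B\subset(0,\infty)^2$, the expected number of destructions with $(t,y/N)\in B$ is $O(N)$.
\end{lemma}
\begin{proof}
The function $t\mapsto N^{-1}\sum_{y>x_0}\phi(t,y/N)U_{Nt}(y)$ has compact support, so its increments add up to zero. Its explicit dependence on $t$, the crossings of the bond $(x_0,x_0+1)$ and the destructions give three of the terms in \eqref{eq:balance}. Each of the other moves changes it by $O(N^{-2})$, and the relevant clocks ring $O(N^2)$ times on average. The sum of these changes is therefore equal to its compensator $\langle\Pi^N,\partial_x\phi\,J\rangle+O(N^{-1})$, up to a martingale of variance $O(N^{-2})$. For the last assertion, take $\phi\ge\one_B$ supported in $(0,\infty)^2$.
\end{proof}

\section{Asymptotic behavior in the branches}\label{sec:bulk}
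The measures $\Pi^N_\al$ take values in a compact set for the vague topology. Along a subsequence they converge jointly in law, and every limit has the form $dt\,dx\,\Pi_{\al,t,x}(d\sigma)$ with random probability measures $\Pi_{\al,t,x}$. The \emph{limit density} of a member $\eta$ is the random function $u_\al(t,x)=\int\eta(0)\,d\Pi_{\al,t,x}$. For a process on the star, $u$ is the limit in law, for the weak-$*$ topology, of $\eta_{Nt}(\al,\lceil Nx\rceil)$.

\begin{proposition}\label{prop:bulk}
Let $\eta,\xi$ be two members of the family, with limit densities $u,v$. The following holds almost surely.
\begin{enumerate}
\item For a.e. $(t,x)$, the law of $\eta$ under $\Pi_{\al,t,x}$ is $\nu_{\al,u_\al(t,x)}$, and
\begin{equation}\label{eq:UJ}
\int U\,d\Pi_{\al,t,x}=(u_\al-v_\al)^+(t,x),\qquad\int J\,d\Pi_{\al,t,x}=q_\al(u_\al,v_\al)(t,x).
\end{equation}
The limit density of $\zeta^{\al,c}$ is $c$.
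\item Each $u_\al$ is an entropy solution.
\item If $\eta$ and $\xi$ are processes on the star, then
\begin{equation}\label{eq:kato}
\sum_\al q_\al\big(u_\al(t,0+),v_\al(t,0+)\big)\le0\qquad\text{for a.e. }t>0 .
\end{equation}
\end{enumerate}
\end{proposition}
The proof takes up the rest of this section.

\subsection{Local equilibrium}
Let $\cL$ be the generator of the coupled dynamics on $\Z$. Take a local function $\psi$ and $\phi\in C^1_c((0,\infty)^2)$. Clearly $\langle\Pi^N,\phi\,(\psi\circ\tau_1-\psi)\rangle=O(N^{-1})$. By Dynkin's formula, $\langle\Pi^N,\phi\,\cL\psi\rangle$ equals $-N^{-1}\langle\Pi^N,\partial_t\phi\,\psi\rangle$ plus a centered variable of variance $O(N^{-2})$. Hence, almost surely and for a.e. $(t,x)$, the measure $\Pi_{t,x}$ is shift invariant and invariant for $\cL$. Since $\zeta^c$ has the product law $\nu_c$ at all times, the law of large numbers shows that its law under $\Pi_{t,x}$ is also $\nu_c$.

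Fix such a point $(t,x)$. By the ergodic theorem, each member $\eta$ has $\Pi_{t,x}$-a.s. a spatial density $\rho(\eta)$. By Lemma~\ref{lem:order}, any two members are ordered. So $|\eta-\zeta^c|$ has density $|\rho(\eta)-c|$, and the spatial average of a local function $\psi(\eta)$ differs from $\nu_c(\psi)$ by at most $C_\psi|\rho(\eta)-c|$. Letting $c\to\rho(\eta)$, we find that this average equals $\nu_{\rho(\eta)}(\psi)$. Together with the remarks that follow \eqref{eq:J}, this gives
\begin{equation}\label{eq:young}
\int U\,d\Pi_{t,x}=\int\big(\rho(\eta)-\rho(\xi)\big)^+d\Pi_{t,x},\qquad \int J\,d\Pi_{t,x}=\int q\big(\rho(\eta),\rho(\xi)\big)\,d\Pi_{t,x}.
\end{equation}
Let $\mu_{t,x}$ be the law of $\rho(\eta)$ under $\Pi_{t,x}$. Point 1 of Proposition~\ref{prop:bulk} now follows from the next lemma.

\subsection{Absence of oscillations}
\begin{lemma}\label{lem:dirac}
Almost surely, $\mu_{t,x}$ is a Dirac mass for a.e. $(t,x)$.
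\end{lemma}
\begin{proof}
For $c\in[0,K]$, define the following functions of $(t,x)$:
\[
\bar U=\int(\rho-c)^+d\mu,\quad \bar V=\int(c-\rho)^+d\mu,\quad \bar J^U=\int q(\rho,c)\,d\mu,\quad \bar J^V=\int q(c,\rho)\,d\mu .
\]
We shall prove that
\begin{equation}\label{eq:tartar}
\bar J^U\,\bar V=\bar U\,\bar J^V .
\end{equation}

\paragraph{Step 1: an interaction functional.} Fix $c\in\cQ$. Let $U,V$ be the discrepancies of the pair $(\eta,\zeta^c)$, and set $J^U(x)=J(\tau_x\eta,\tau_x\zeta^c)$ and $J^V(x)=J(\tau_x\zeta^c,\tau_x\eta)$. Fix $\phi\in C_c^\infty((0,\infty)^2)$ and a smooth probability density $\omega$ supported in $[-1,1]$, and put $\omega_a=a^{-1}\omega(\cdot/a)$. For small $\eps>0$ and $1\le\ell\le\eps N$, let
\[
W(z)=\int_{-\infty}^z(\omega_\ell-\omega_{\eps N}),\qquad
\Phi(t)=\frac1{N^2}\sum_{x,y}\phi\Big(t,\frac xN\Big)W(x-y)\,U_{Nt}(x)\,V_{Nt}(y).
\]
We have $|W|\le1$ and $W=0$ outside $[-\eps N,\eps N]$. Furthermore,
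\[
\sum_{z\in\Z}\sup_{|h|\le R}|W'(z+h)|\le C,\qquad\sum_{z\in\Z}\sup_{|h|\le R}|W''(z+h)|\le \frac C\ell .
\]
Here and below, $C$ and the symbols $O(\cdot)$ are independent of $N$, $\ell$ and $\eps$.

The increments of $\Phi$ add up to zero. By Lemma~\ref{lem:disc}, they are of three kinds.
\begin{itemize}
\item The explicit dependence on $t$ contributes $O(\eps)$.
\item A destruction changes $\Phi$ by $O(\eps/N)$. By Lemma~\ref{lem:balance}, the destructions contribute $O(\eps)$ in $L^1$.
\item A move affects only one of $U$ and $V$, and changes $\Phi$ by $O(N^{-2})$. The sum of these changes equals its compensator up to a martingale of variance $O(N^{-2})$. By Taylor's formula, the compensator is $Z^N_\ell-Z^N_{\eps N}+O(\eps+1/\ell)$, where
\[
Z^N_a=\frac1N\int\sum_{x,y}\phi\Big(t,\frac xN\Big)\,\omega_a(x-y)\,\big[J^U(x)V(y)-U(x)J^V(y)\big]_{Nt}\,dt .
\]
The error $O(\eps)$ comes from the derivative of $\phi$, and the error $O(1/\ell)$ from $W''$.
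\end{itemize}
Therefore
\begin{equation}\label{eq:ZZ}
\limsup_{N\to\infty}\E\,|Z^N_\ell-Z^N_{\eps N}|\le C(\eps+1/\ell).
\end{equation}

\paragraph{Step 2: passage to the limit.} For fixed $\ell$, $Z^N_\ell=\langle\Pi^N,\phi\,\psi_\ell\rangle$, where $\psi_\ell$ is a local function that vanishes on ordered pairs. Indeed $V=J^V=0$ if $\eta\ge\zeta^c$, and $U=J^U=0$ if $\eta\le\zeta^c$. Thus $Z^N_\ell\to0$ in $L^1$.

For fixed $\eps$, the first term of $Z^N_{\eps N}$ is the integral of $\phi J^U$ against
\[
G^N(t,x)=\sum_y\omega_{\eps N}(Nx-y)V_{Nt}(y).
\]
This function is Lipschitz continuous in $x$, uniformly in $N$. As in Lemma~\ref{lem:balance}, $G^N(\cdot,x)$ is locally the sum of three processes: a uniformly Lipschitz one, a martingale that tends to $0$, and a monotone one whose expected variation is bounded. So replacing $G^N$ by its average over the time interval $(t,t+h)$ produces an error of at most $C_\eps h+o(1)$ in $L^1$. This average is, up to an error that vanishes uniformly, a continuous function of $\Pi^N$ with values in the continuous functions of $(t,x)$. We may therefore let $N\to\infty$ in the product, and then $h\to0$. The second term of $Z^N_{\eps N}$ is handled in the same way, the mollified factor being $\phi U$. By \eqref{eq:young} and \eqref{eq:ZZ},
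\[
\E\,\Big|\iiint\phi(t,x)\,\omega_\eps(x-y)\big[\bar J^U(t,x)\bar V(t,y)-\bar U(t,x)\bar J^V(t,y)\big]\,dy\,dx\,dt\Big|\le C(\eps+1/\ell).
\]
Let $\ell\to\infty$ and $\eps\to0$. We obtain that, almost surely and for a.e. $(t,x)$, \eqref{eq:tartar} holds for all $c\in\cQ$. By continuity it holds for all $c\in[0,K]$.

\paragraph{Step 3: reduction of the measure.} Fix such a point $(t,x)$, and suppose that the convex hull of the support of $\mu_{t,x}$ has a nonempty interior $I$. Primes now denote derivatives with respect to $c$. On $I$ we have $\bar U,\bar V>0$ and, almost everywhere,
\[
\bar U'<0<\bar V',\qquad(\bar J^U)'=f'\bar U',\qquad(\bar J^V)'=f'\bar V' .
\]
The locally Lipschitz function $S=\bar J^U/\bar U=\bar J^V/\bar V$ thus satisfies
\[
S'=(f'-S)\,\bar U'/\bar U=(f'-S)\,\bar V'/\bar V .
\]
The two logarithmic derivatives have opposite signs, so $f'=S$ and $S'=0$ a.e. on $I$. This contradicts \eqref{eq:nl}.
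\end{proof}

\subsection{Entropy inequalities}
Apply \eqref{eq:balance} to the pairs $(\eta,\zeta^c)$ and $(\zeta^c,\eta)$, with $\phi\ge0$ supported in $(0,\infty)^2$. By \eqref{eq:UJ}, the limit is \eqref{eq:entropy} for $c\in\cQ$, and hence for all $c$. This proves point 2.

For point 3, let $C_{\al,R}$ be the current of $U$ across the bond $(R,R+1)$ of the branch $\al$. By Lemma~\ref{lem:disc},
\[
t\mapsto\sum_\al C_{\al,R}(t)+\sum_{s\in\Lambda}U_t(s)
\]
is nonincreasing, and the second sum is bounded. Write \eqref{eq:balance} with $x_0=R$ and the same $\phi\ge0$ in every branch, and add. In the limit,
\[
\sum_\al\iint\partial_t\phi\,(u_\al-v_\al)^++\partial_x\phi\;q_\al(u_\al,v_\al)\,dx\,dt\ge0 .
\]
Choose
\begin{equation}\label{eq:cutoff}
\phi(t,x)=\beta(t)\,\chi(x/\delta),
\end{equation}
where $0\le\beta\in C_c^\infty(0,\infty)$, and $0\le\chi\in C_c^\infty([0,\infty))$ equals $1$ near $0$. Since the traces are strong, letting $\delta\to0$ gives \eqref{eq:kato}. The proof of Proposition~\ref{prop:bulk} is complete.

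\section{The fluxes involved in the effective junction condition}\label{sec:flux}
\subsection{Stationary currents in truncated domains}\label{sec:trunc}
Let $L\ge2R$ and $k\in[0,K]^m$. In the \emph{truncated system}, the sites $(\al,x)$ with $x>L$ are removed. A clock of the branch $\al$ that involves one remaining site and one removed site is kept, and each of its rings carries an additional uniform mark $r\in[0,1]$. For the purpose of that ring, the removed site is deemed to contain a number of particles equal to the quantile of order $r$ of $\theta_{\al,k_\al}$. These are the reservoirs of \cite{Bah12}.

The truncated system is a finite Markov chain. Given one of its invariant measures, let $F^L_\al(k)$ be the mean net rate at which particles leave through the reservoir $\al$. This is also the mean current across any bond $(x,x+1)$ of that branch with $R\le x\le L-R$.

\begin{lemma}\label{lem:FL}
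The vector $F^L(k)$ does not depend on the choice of the invariant measure. The maps $F^L$ are bounded and Lipschitz continuous, uniformly in $L$, and they satisfy \eqref{eq:diss}.
\end{lemma}
\begin{proof}
Boundedness is clear. Take invariant measures for the parameters $k$ and $k'$, and run the two systems $\eta,\xi$ with the same clocks and marks. Averaging in time gives a stationary coupling with the given marginals. Let $e_\al$ and $e'_\al$ be the mean net rates at which the clocks of the reservoir $\al$ decrease the total masses of $U$ and of $V$. Then
\[
F^L_\al(k)-F^L_\al(k')=e_\al-e'_\al .
\]
The other clocks cannot increase these masses, so stationarity gives $\sum_\al e_\al\le0$ and $\sum_\al e'_\al\le0$.

By Lemma~\ref{lem:disc}, a unit of $U$ can enter from the reservoir $\al$ only if the quantile for $k_\al$ exceeds the quantile for $k'_\al$. The quantiles are ordered integers with means $k_\al$ and $k'_\al$, so this has probability at most $(k_\al-k'_\al)^+$. Hence
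\[
e_\al\ge-C(k_\al-k'_\al)^+,\qquad e'_\al\ge-C(k'_\al-k_\al)^+,
\]
with $C$ independent of $L$. It follows that $\sum_\al(|e_\al|+|e'_\al|)\le2C\sum_\al|k_\al-k'_\al|$. This is the Lipschitz bound, and for $k=k'$ it is the first assertion. Finally,
\[
\sum_{k_\al>k'_\al}(e_\al-e'_\al)\le\sum_{k_\al>k'_\al}e_\al\le-\sum_{k_\al\le k'_\al}e_\al\le0 .\qedhere
\]
\end{proof}

\subsection{Passage to the limit as $L\to\infty$}
By Lemma~\ref{lem:FL} and the Arzel\`a-Ascoli theorem, the sequence $(F^L)$ has uniform limit points. From now on we fix one of them,
\[
\tF=\lim_{n\to\infty}F^{L_n}.
\]
It is Lipschitz continuous and satisfies \eqref{eq:diss}. We shall see in \S~\ref{sec:proof} that there is only one limit point.

\begin{proposition}[Existence of correctors]\label{prop:corr}
For each $k\in[0,K]^m$ there is a stationary coupled family $(\xi,(\zeta^{\al,c})_{\al,c})$, with $\xi$ a process on the star, such that for all $\al$, $c\in\cQ$ and $x\ge R$:
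\begin{enumerate}
\item for the pair $(\xi,\zeta^{\al,0})$, one has $\E\,C_x(1)=\tF_\al(k)$;
\item for the pair $(\xi,\zeta^{\al,c})$ with $c\ge k_\al$, one has $\E\,C_x(1)\ge0$;
\item for the pair $(\zeta^{\al,c},\xi)$ with $c\le k_\al$, one has $\E\,C_x(1)\ge0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Truncate each equilibrium process $\zeta^{\al,c}$ to $(-\infty,L]$, with a reservoir of density $c$. The restriction of $\nu_{\al,c}$ remains invariant. Indeed, for a local function of the sites $x\le L$, the truncated generator and the full one have the same integral against the product measure.

Couple all these processes with the truncated system of parameter $k$, using the same clocks and marks. The joint process is Feller on a compact space. Averaging in time gives an invariant measure under which each $\zeta^{\al,c}$ keeps its product law.

Let $R\le x\le L-R$. Since $\zeta^{\al,0}\equiv0$, the mean current in 1 is $F^L_\al(k)$. If $c\ge k_\al$, no unit of $(\xi-\zeta^{\al,c})^+$ enters from the reservoir. The mass of this field in $(x,L]$ is stationary, and it can only increase by crossings of $(x,x+1)$. This gives 2, and 3 is symmetric.

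Now take $L=L_n$ and extract a weakly convergent subsequence of the invariant measures. On a given local function, the truncated and full generators agree for large $n$, so the limit is invariant for the full coupled dynamics. The mean currents are expectations of local functions, and 1--3 pass to the limit.
\end{proof}
We call this stationary family a \emph{corrector} for $k$.

\section{Further properties of the correctors}\label{sec:corr}
\begin{definition}\label{def:compat}
A random variable $A$ with values in $[0,K]$ is \emph{compatible} with $k_\al$ if
\[
\E\,q_\al(A,c)\ge0\quad\text{for all }c\in[k_\al,K],\qquad\E\,q_\al(c,A)\ge0\quad\text{for all }c\in[0,k_\al].
\]
\end{definition}
From \eqref{eq:q}, a constant $\kappa_\al$ is compatible with $k_\al$ if and only if $f_\al(\kappa_\al)=g_\al(\kappa_\al,k_\al)$.

\begin{proposition}[Densities at infinity]\label{prop:A}
Consider a corrector for $k$. There is a random vector $A^k\in[0,K]^m$, which is a measurable function of the initial state of the corrector, with the following properties.
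\begin{enumerate}
\item For each $\al$, $A^k_\al$ is compatible with $k_\al$, and $\E f_\al(A^k_\al)=\tF_\al(k)$.
\item Let $(v,A)$ be any joint limit in law, along a sequence $N\to\infty$, of the rescaled density of $\xi$ and of $A^k$. Then almost surely $v(t,0+)=A$ for a.e. $t>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work in a fixed branch.

\paragraph{Step 1: asymptotic currents.} Fix $c\in\cQ$ and consider the pair $(\xi,\zeta^c)$. The process $C_x$ has stationary integrable increments. By the ergodic theorem,
\[
Q^x_c=\lim_{t\to\infty}C_x(t)/t
\]
exists almost surely and in $L^1$. It is bounded by the total rate of the clocks that cross one bond.

We claim that $Q^x_c$ is almost surely a function of the initial state. Let $\Sigma_t$ be the state of the corrector at time $t$, and write $\E[Q^x_c\mid\Sigma_0]=h(\Sigma_0)$. The variable $Q_c^x$ is invariant under time shifts. By the Markov property, its conditional expectation given the history up to time $t$ is $h(\Sigma_t)$, which therefore converges to $Q^x_c$ in $L^1$. By stationarity, $\E|Q^x_c-h(\Sigma_t)|$ does not depend on $t$. So it vanishes, which proves the claim.

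By \eqref{eq:balance0}, $Q^x_c$ is nonincreasing in $x$, and $\E(Q^x_c-Q^{x'}_c)=\E\,D_{x,x'}(1)$. Let $Q_c=\lim_{x\to\infty}Q^x_c$. The mean number of units of $U$ destroyed per unit time on the whole half-line $(x,\infty)$ is then
\begin{equation}\label{eq:tail}
\E(Q^x_c-Q_c),\qquad\text{which tends to }0\text{ as }x\to\infty .
\end{equation}
Define $\widehat Q^x_c$ and $\widehat Q_c$ in the same way for the pair $(\zeta^c,\xi)$.

\paragraph{Step 2: link with the macroscopic trace.} Take a joint limit in law of $\Pi^N$ and of all the variables of Step 1. The law of the latter does not depend on $N$, and we keep their names. Apply \eqref{eq:balance} with the test-function \eqref{eq:cutoff}. After an integration by parts, the term containing $C_{x_0}$ converges to $Q^{x_0}_c\int\beta$. The expectation of the sum over destructions is bounded by means of \eqref{eq:tail}. Using \eqref{eq:UJ}, we get
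\[
\E\,\Big|\,Q^{x_0}_c\int\beta\,dt+\iint\partial_t\phi\,(v-c)^++\partial_x\phi\;q(v,c)\,dx\,dt\,\Big|\le C_{\beta,\chi}\,\E(Q^{x_0}_c-Q_c).
\]
Let $x_0\to\infty$ and then $\delta\to0$. Since $\beta$ is arbitrary, we obtain almost surely, for a.e. $t$ and all $c\in\cQ$,
\begin{equation}\label{eq:Qtrace}
q\big(v(t,0+),c\big)=Q_c,\qquad\text{and similarly}\qquad q\big(c,v(t,0+)\big)=\widehat Q_c .
\end{equation}

\paragraph{Step 3: conclusion.} The continuous map $a\mapsto(q(a,c))_{c\in\cQ}$ is injective on $[0,K]$. Indeed, if $a<a'$, then for $c\in(a,a')$ we have $q(a,c)=0$, whereas $q(a',c)=f(a')-f(c)$ does not vanish identically. The map is thus a homeomorphism onto its compact image. By \eqref{eq:Qtrace}, $(Q_c)_{c\in\cQ}$ lies almost surely in this image. Let $A^k_\al$ be its preimage. This is a function of the initial state, and its definition does not involve the sequence $N$.

Point 2 follows from \eqref{eq:Qtrace}. So do the identities $Q_c=q(A^k_\al,c)$ and $\widehat Q_c=q(c,A^k_\al)$. Since $\E Q_c=\lim_{x\to\infty}\E\,C_x(1)$, and likewise for $\widehat Q_c$, point 1 follows from Proposition~\ref{prop:corr}. Here we use that $q$ is continuous, that $q(a,0)=f(a)$, and that $q(a,K)=q(0,a)=0$.
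\end{proof}

\begin{lemma}\label{lem:compat}
If a random variable $A$ and a constant $\kappa_\al$ are both compatible with $k_\al$, then $\E\,q_\al(A,\kappa_\al)\ge0$ and $\E\,q_\al(\kappa_\al,A)\ge0$.
\end{lemma}
\begin{proof}
Drop the index $\al$. If $\kappa\ge k$, the first inequality is part of the compatibility of $A$. For the second one, write
\[
q(\kappa,A)=q(\kappa,\max(A,k))+q(k,A).
\]
The first term is nonnegative because $\kappa$ is compatible with $k$. The second has a nonnegative expectation because $A$ is. If $\kappa\le k$, argue symmetrically with $q(A,\kappa)=q(\min(A,k),\kappa)+q(A,k)$.
\end{proof}

\section{A comparison principle for the effective problem}\label{sec:comp}
The following argument is standard in the theory of germs \cite{AKR,ACD}. Let $M=\max_\al\|f_\al'\|_\infty$.

\begin{proposition}\label{prop:comp}
If $u$ and $v$ are $\tF$-solutions with initial data $u^0$ and $v^0$, then for all $r>0$ and a.e. $t>0$,
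\[
\sum_\al\int_0^r(u_\al-v_\al)^+(t,x)\,dx\le\sum_\al\int_0^{r+Mt}(u^0_\al-v^0_\al)^+\,dx .
\]
In particular, there is at most one $\tF$-solution with a given initial datum.
\end{proposition}
\begin{proof}
For a.e. $t$, the traces $\kappa=u(t,0+)$ and $\kappa'=v(t,0+)$ satisfy, by \eqref{eq:junction} and \eqref{eq:diss},
\begin{equation}\label{eq:germdiss}
\sum_\al q_\al(\kappa_\al,\kappa'_\al)=\sum_{\kappa_\al>\kappa'_\al}\big(\tF_\al(\kappa)-\tF_\al(\kappa')\big)\le0 .
\end{equation}
Integrate Kruzhkov's inequality in each branch over the trapezoid $\{0<s<t,\ 0<x<r+M(t-s)\}$, using the strong traces at $s=0$ and $x=0$. The slanted side gives a term of the right sign, since $|q_\al(a,c)|\le M(a-c)^+$. After summing over $\al$, so does the side $x=0$, by \eqref{eq:germdiss}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
\subsection{Testing against the correctors}
\begin{lemma}\label{lem:test}
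Let $u$ be a limit density of a sequence $\eta^N$ of processes on the star, and let $k\in[0,K]^m$. Almost surely, for a.e. $t$, the trace $\kappa=u(t,0+)$ satisfies
\begin{equation}\label{eq:test}
\sum_\al\E'q_\al(\kappa_\al,A^k_\al)\le0,\qquad\sum_\al\E'q_\al(A^k_\al,\kappa_\al)\le0,
\end{equation}
where $\E'$ is the expectation with respect to $A^k$ only.
\end{lemma}
\begin{proof}
Run $\eta^N$ and a corrector for $k$ with the same clocks and with independent initial states. The process $\eta^N$ is a function of its initial state and of the clocks, while $A^k$ is a function of the initial state of the corrector. They are therefore independent.

Extract a further subsequence along which the whole family and $A^k$ converge jointly in law. In the limit, $u$ and $A^k$ are still independent. By Proposition~\ref{prop:A}, the limit density of $\xi$ has trace $A^k$. So \eqref{eq:kato}, applied to $(\eta^N,\xi)$ and to $(\xi,\eta^N)$, gives \eqref{eq:test} without the expectations $\E'$, almost surely and for a.e. $t$. We conclude by independence and Fubini's theorem.
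\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
\paragraph{Step 1: the junction condition.} Let $\eta_0^N$ have profile $u^0$, and let $u$ be a limit density of $\eta^N$. By Proposition~\ref{prop:bulk}, its components are entropy solutions.

Let $k\in[0,K]^m$. By Proposition~\ref{prop:A}, the numbers $\E' q_\al(A^k_\al,k_\al)$ and $\E' q_\al(k_\al,A^k_\al)$ are nonnegative, and their difference is $\tF_\al(k)-f_\al(k_\al)$. Since $q_\al$ is Lipschitz continuous, \eqref{eq:test} yields
\[
\sum_\al|\tF_\al(k)-f_\al(k_\al)|\le\sum_\al\E'\big[q_\al(A^k_\al,k_\al)+q_\al(k_\al,A^k_\al)\big]\le2M\sum_\al|k_\al-u_\al(t,0+)| .
\]
Almost surely and for a.e. $t$, this holds for all $k\in\cQ^m$. Letting $k\to u(t,0+)$, we obtain \eqref{eq:junction} with $\tF$ in place of $F$.

\paragraph{Step 2: convergence.} For $\chi\in C^1_c(0,\infty)$, the process
\[
t\mapsto N^{-1}\sum_x\chi(x/N)\,\eta^N_{Nt}(\al,x)
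\]
is the sum of a uniformly Lipschitz process and of a martingale that tends to $0$ locally uniformly. Hence $u(t,\cdot)$ tends weakly to $u^0$ as $t\to0$, and the strong trace $u(0+,\cdot)$ equals $u^0$.

Thus every limit density is almost surely an $\tF$-solution with initial datum $u^0$. By Proposition~\ref{prop:comp}, it is deterministic and does not depend on the subsequence, so the whole sequence converges in probability. The equicontinuity in time just noted gives \eqref{eq:hydro} for $\chi\in C_c^1(0,\infty)$. The general case follows because $\eta^N\le K$. Point 1 of Proposition~\ref{prop:bulk} gives \eqref{eq:loceq}.

Every $u^0$ is the profile of a sequence of product measures. So the $\tF$-solution exists for every $u^0$. Being the hydrodynamic limit, it does not depend on the choice of the limit point $\tF$.

\paragraph{Step 3: identification of $\tF$.} Let $u$ be the solution with constant initial datum $k$. By uniqueness, $u(\lambda t,\lambda x)=u(t,x)$ for all $\lambda>0$. Its trace is therefore a constant vector $\kappa$, which does not depend on $\tF$.

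Let $c\ge k_\al$. Integrating the first inequality of \eqref{eq:entropy} over a trapezoid gives
\[
0\le\int_0^r(u_\al-c)^+(t,x)\,dx\le t\,q_\al(\kappa_\al,c).
\]
In the same way $q_\al(c,\kappa_\al)\ge0$ for $c\le k_\al$. Hence $\kappa_\al$ is compatible with $k_\al$.

By Lemma~\ref{lem:compat}, all the terms of the two sums in \eqref{eq:test} are nonnegative, so they all vanish. Subtracting them and using \eqref{eq:q}, we find
\[
\tF_\al(k)=\E' f_\al(A^k_\al)=f_\al(\kappa_\al).
\]
The right-hand side does not depend on $\tF$. The sequence $(F^L)$ thus has a single limit point $F$. This proves points 1 and 2 of the theorem.

\paragraph{Step 4: point 3.} The vector $\kappa$ of Step 3 belongs to $\cG$ and satisfies $F_\al(k)=f_\al(\kappa_\al)=g_\al(\kappa_\al,k_\al)$. Let $\kappa'\in\cG$ also satisfy $f_\al(\kappa'_\al)=g_\al(\kappa'_\al,k_\al)$ for all $\al$. By Lemma~\ref{lem:compat}, the numbers $q_\al(\kappa_\al,\kappa'_\al)$ and $q_\al(\kappa'_\al,\kappa_\al)$ are nonnegative. By \eqref{eq:germdiss} they vanish, so $f_\al(\kappa'_\al)=f_\al(\kappa_\al)=F_\al(k)$. \qed

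\subsection{Finite networks}
Consider a finite graph whose edges $e$ have lengths $l_e>0$. Replace the edge $e$ by a segment of $\lfloor Nl_e\rfloor$ sites carrying a dynamics that satisfies [H0]--[H2]. At each vertex $o$, connect the first $R$ sites of the adjacent edges by a junction that satisfies [H3] and does not depend on $N$. Let $F^o$ be the map given by Theorem~\ref{th:main} for the star obtained by extending these edges to infinity.

\begin{corollary}
If the initial configurations have a profile, then the density converges in the sense of \eqref{eq:hydro} and \eqref{eq:loceq}. The limit is the unique family of entropy solutions on the edges that has this initial datum and satisfies \eqref{eq:junction}, with $F=F^o$, at each vertex $o$.
\end{corollary}
\begin{proof}
The arguments of \S~\ref{sec:bulk} are local, so every limit density is an entropy solution on each edge. Given a vertex $o$, let a corrector of its star share the clocks of the network at $o$ and on the nearest third of each adjacent edge, and use independent clocks elsewhere. The proof of \eqref{eq:kato} only involves test-functions supported near $o$. Hence Lemma~\ref{lem:test} and Step 1 above give the junction condition at $o$. Uniqueness follows by integrating Kruzhkov's inequality over all the edges and using \eqref{eq:germdiss} at each vertex. We conclude as in Step 2.
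\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:order}}\label{app}
Start the coupled process from the given measure. By shift invariance, the moves of $U$ do not change the expectation of $U(0)$. By stationarity, this expectation is constant in time. Hence almost surely no destruction ever occurs.

Suppose that, with positive probability, $U$ is nonzero at some site and $V$ is nonzero at another. We may fix these two sites. By [H0], they are the two ends of a path of distinct sites $x_0,\dots,x_n$ with $p(x_{i+1}-x_i)>0$ for all $i$.

With positive probability, independently of the initial state, the following happens during the time interval $[0,1]$. The clocks $(x_0,x_1),\dots,(x_{n-1},x_n)$ ring in this order, and this sweep is repeated $Kn(n+1)$ times. All their marks are smaller than the least positive value of $b$. No other clock involving a site of the path rings.

At each of these rings, by [H1], a particle jumps whenever the departure site is nonempty and the arrival site is not full. Each jump increases $\sum_i i\,\eta(x_i)$, which is at most $Kn(n+1)/2$. So at time $1$ both configurations are packed against the end of the path: if $x_i$ is nonempty and $i<n$, then $x_{i+1}$ is full. Two packed configurations are ordered on the path. Both $U$ and $V$ were present on the path at time $0$, and no unit has left it. A destruction has therefore occurred, which is a contradiction. \qed

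\end{document}
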